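\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The End-Point Hardy Uncertainty Principle with a Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Uncertainty principle, Schr\"odinger evolutions, unique continuation}
\subjclass{Primary: 35B60. Secondary: 35Q41, 42B10}

\begin{abstract}
We find the sharp form of the end-point Hardy uncertainty principle for Schr\"odinger evolutions with a potential. If the exponents of the two critical Gaussians are multiplied by $1+\gamma_0/\log^2|x|$ and $1+\gamma_1/\log^2|x|$, uniqueness holds in the class of potentials of Escauriaza, Kenig, Ponce and Vega exactly when $\gamma_0+\gamma_1>\pi^2/16$. The proof of uniqueness uses real variables only. It covers every bounded potential if the solution has enough moments. Without such a hypothesis the principle is false: there is a bounded real potential with a nonzero solution that has compact support at two different times.
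\end{abstract}
\maketitle

\section{Introduction}

Hardy's theorem \cite{Har} limits the simultaneous Gaussian decay of a function $f$ and of
\[
\hat f(\xi)=(2\pi)^{-\frac n2}\int_{\Rn}e^{-i\xi\cdot x}f(x)\,dx .
\]
Its $L^2$ form \cite{CoPr} rules out the critical rate as well:
\smallskip

$(A)$ \emph{If $e^{|x|^2/\beta^2}f$ and $e^{4|\xi|^2/\alpha^2}\hat f$ belong to $L^2(\Rn)$ and $1/\alpha\beta\ge1/4$, then $f\equiv0$.}
\smallskip

Consider the evolution
\begin{equation}\label{E:eq}
\partial_tu=i\left(\triangle u+V(x,t)u\right)\quad\text{in }\Rn\times[0,T],
\end{equation}
where $V$ is bounded and possibly complex. By a solution we mean a distributional solution in $C([0,T],L^2(\Rn))$. When $V\equiv0$,
\begin{equation}\label{E:free}
u(x,t)=(2it)^{-\frac n2}e^{i|x|^2/4t}\big(e^{i|\cdot|^2/4t}u(0)\big)^{\wedge}(x/2t),
\end{equation}
so $(A)$ is the free case of the following statement:
\smallskip

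$(A')$ \emph{If $e^{|x|^2/\beta^2}u(0)$ and $e^{|x|^2/\alpha^2}u(T)$ belong to $L^2(\Rn)$ and $T/\alpha\beta\ge1/4$, then $u\equiv0$.}
\smallskip

Cowling, Escauriaza, Kenig, Ponce and Vega \cite{CEKPV} proved $(A)$, end-point included, by real-variable methods. The last four authors \cite{EKPV08,EKPV10} proved $(A')$ for $T/\alpha\beta>1/4$, assuming either that $\|V\|_{L^1([0,T],L^\infty(|x|>R))}\to0$ as $R\to\infty$, or that
\begin{equation}\label{E:H}
V=V_1(x)+V_2(x,t),\quad V_1\text{ real},\quad
\sup_{[0,T]}\big\|e^{T^2|x|^2/(\alpha t+\beta(T-t))^2}V_2(t)\big\|_\infty<\infty .
\end{equation}
At the end-point $T/\alpha\beta=1/4$, $(A')$ can fail. There are examples with a complex potential \cite{EKPV10} and with real electric and magnetic potentials \cite{CF}. Recently Fu and Sun \cite{FS}, answering a question in \cite{EKPV12}, gave one with a real, compactly supported potential. Their solutions improve on the critical Gaussian by a power of $|x|$.

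This leaves two questions. How much extra decay restores uniqueness at the end-point? Can the hypotheses on $V$ be replaced by boundedness alone? We answer both. Set
\[
\omega_\gamma(s)=s^2\Big(1+\frac{\gamma}{\log^2(e+s)}\Big),\qquad s\ge0,\ \gamma\in\R,
\]
and $\Rn_+=\{x\in\Rn:x_1>0\}$.

\begin{theorem}\label{T:1}
Let $n\ge1$, $T/\alpha\beta=1/4$ and $\gamma_0+\gamma_1>\pi^2/16$. Let $u$ solve \eqref{E:eq} with $V$ bounded, and suppose that
\begin{equation}\label{E:decay}
\|e^{\omega_{\gamma_0}(x_1)/\beta^2}u(0)\|_{L^2(\Rn_+)}+\|e^{\omega_{\gamma_1}(x_1)/\alpha^2}u(T)\|_{L^2(\Rn_+)}<\infty .
\end{equation}
Then $u\equiv0$, provided that one of the following holds:
\begin{enumerate}
\item[(a)] $\sup_{[0,T]}\|x_1^Ku(t)\|_{L^2(\Rn_+)}<\infty$ for $K=3+2T^2\|V\|_\infty^2$;
\item[(b)] $\|V\|_{L^1([0,T],L^\infty(x_1>R))}\to0$ as $R\to\infty$;
\item[(c)] $V$ satisfies \eqref{E:H}, and $e^{\e|x|^2}u(0),\,e^{\e|x|^2}u(T)\in L^2(\Rn)$ for some $\e>0$.
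\end{enumerate}
\end{theorem}

When $T/\alpha\beta>1/4$ one can enlarge $\alpha$ and take $\gamma_0=0$, $\gamma_1=1$. Thus Theorem \ref{T:1} contains the uniqueness theorem of \cite{EKPV10}. The constant $\pi^2/16$ is optimal, and uniqueness fails on the borderline itself.

\begin{theorem}\label{T:2}
Let $n\ge1$, $T/\alpha\beta=1/4$ and $\gamma_0+\gamma_1\le\pi^2/16$. There are a real potential $V\in C_0^\infty(\Rn\times[0,T])$ and a smooth solution $u\not\equiv0$ of \eqref{E:eq} with
\[
\|e^{\omega_{\gamma_0}(|x|)/\beta^2}u(0)\|_{L^2(\Rn)}+\|e^{\omega_{\gamma_1}(|x|)/\alpha^2}u(T)\|_{L^2(\Rn)}<\infty .
\]
If only \eqref{E:decay} is required, one can take $V\equiv0$.
\end{theorem}

So the power gain of \cite{FS} can be raised to $\exp(-c|x|^2/\log^2|x|)$, and the best $c$ is known. Taking $t=1/2$ in \eqref{E:free}, we also obtain a sharp one-sided form of $(A)$.

\begin{corollary}
Let $1/\alpha\beta=1/4$. The conditions $f\in L^2(\Rn)$ and
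\[
\|e^{\omega_{\gamma_0}(x_1)/\beta^2}f\|_{L^2(\Rn_+)}+\|e^{4\omega_{\gamma_1}(\xi_1)/\alpha^2}\hat f\|_{L^2(\Rn_+)}<\infty
\]
force $f\equiv0$ if and only if $\gamma_0+\gamma_1>\pi^2/16$.
\end{corollary}

Earlier one-sided results are due to Nazarov \cite{Naz} for the Fourier transform, and are given in \cite[\S5]{EKPV12} for \eqref{E:eq}.

One would like Theorem \ref{T:1} to hold for all bounded potentials, without (a), (b) or (c). This is false, however fast the decay at the two times.

\begin{theorem}\label{T:3}
Let $n\ge1$, $T>0$ and $K\ge0$. There are a real potential $V\in L^\infty(\Rn\times[0,T])$ and a solution $u\not\equiv0$ of \eqref{E:eq} such that $u(0)$ and $u(T)$ have compact support and
\[
\sup_{[0,T]}\|(1+|x|)^Ku(t)\|_{L^2(\Rn)}<\infty .
\]
\end{theorem}

Hence $(A')$ fails for general bounded real potentials, for every $\alpha$ and $\beta$. Also, the number of moments in (a) has to depend on $V$. The potentials in Theorems \ref{T:2} and \ref{T:3} depend on time. In Theorem \ref{T:4} below we observe that $(A')$ holds unchanged for real potentials $V=V(x_1)$.

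The proof of Theorem \ref{T:1} starts from the commutator calculus of \cite{EKPV08,EKPV10}, applied to linear weights. After reducing to the time interval $[-1,1]$, we study
\begin{equation}\label{E:h}
h(r,\theta)=\log\big\|e^{rx_1\cos\theta/\sqrt2}\,u(\tan\theta)\big\|_{L^2(\Rn)},\qquad r>0,\ |\theta|\le\tfrac\pi4,
\end{equation}
and regard $(r,\theta)$ as polar coordinates in a quadrant. For a free wave, the Hessian of $h$ is twice the covariance matrix of a position and a momentum operator. The Robertson--Schr\"odinger form of Heisenberg's inequality then reads
\begin{equation}\label{E:MA}
\det D^2h\ge1,
\end{equation}
while \eqref{E:decay} bounds $h$ on the two sides of the quadrant. The critical Gaussian gives $h=r^2/2$, up to a constant. This is the degenerate case of the Monge--Amp\`ere problem in a quadrant studied by Le and Savin \cite{LS}, although we use none of their results.

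We prove a weak form of \eqref{E:MA} which tolerates a bounded potential, and test it against an explicit matrix field. With $\tau=\log r$, the outcome is essentially
\[
(\gamma_0+\gamma_1)\int\frac{y^2}{\tau^2}\,d\tau\le\frac{\pi^2}4\int (y')^2\,d\tau
\]
for slowly varying functions $y(\tau)$. The threshold $\pi^2/16$ thus comes from the best constant $1/4$ in Hardy's integral inequality.

\section{Uniqueness by real-variable methods}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Rn)$. The letter $N$ denotes a constant which may change from line to line. By Gronwall's inequality, a nonzero solution has $u(t)\ne0$ for every $t$.

We shall use the lens transformation. If $\ell(t)>0$, $ds/dt=\ell^{-2}$ and
\begin{equation}\label{E:lens}
u(x,t)=\ell^{-\frac n2}e^{i\ell'|x|^2/4\ell}\,v(x/\ell,s),
\end{equation}
then $u$ solves the equation with potential $V$ if and only if $v(y,s)$ solves it with potential $\ell^2V(\ell y,t)-\ell^3\ell''|y|^2/4$. When $T/\alpha\beta=1/4$, the choice
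\begin{equation}\label{E:appell}
\ell(t)=\frac{\alpha t+\beta(T-t)}{\sqrt8\,T}
\end{equation}
lets $s$ run over $[-1,1]$. This is the Appell transformation used in \cite{EKPV10}. The exponents $\omega_{\gamma_0}/\beta^2$ and $\omega_{\gamma_1}/\alpha^2$ become
\begin{equation}\label{E:newweights}
\frac{y^2}8\Big(1+\frac{\gamma_j}{\log^2y}+O(\log^{-3}y)\Big),\qquad y\to+\infty,
\end{equation}
with $j=0$ at time $-1$ and $j=1$ at time $1$.

Our calculations are justified by regularizing in $x$. Let $u\not\equiv0$ be a solution. Let $\varphi(x_1)$ be smooth, with bounded derivatives of every positive order, and assume that $e^\varphi u\in C([0,T],L^2)$. For a standard mollifier $\varrho_\e$ in $x$, put
\[
u_\e=\varrho_\e*u,\qquad f=e^\varphi u_\e,\qquad F=ie^\varphi\varrho_\e*(Vu).
\]
All $x$-derivatives of $f$ and $F$ are bounded in $L^2$, and $f\to e^\varphi u$ in $C([0,T],L^2)$ as $\e\to0$. Moreover $\|F\|\le e^{\e\|\varphi'\|_\infty}\|V\|_\infty\|e^\varphi u\|$, and $\|e^\varphi u(t)\|$ is bounded below. Hence, for small $\e$,
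\begin{equation}\label{E:moll}
\partial_tf=ie^\varphi\triangle(e^{-\varphi}f)+F,\qquad\|F(t)\|\le2\|V\|_\infty\|f(t)\|.
\end{equation}
If the assumption holds for $\varphi=\lambda x_1$ and all $\lambda>0$, then these facts are uniform for $\lambda$ in compact subsets of $(0,\infty)$. In that case the derivatives of $f$ and $F$ also stay in $L^2$ after multiplication by powers of $x_1$.

Two lemmas are needed. The first is the only place where (a), (b) and (c) enter.

\begin{lemma}\label{L:1}
Under the hypotheses of Theorem \ref{T:1}, $e^{\lambda x_1}u\in C([0,T],L^2)$ and
\[
\sup_{[0,T]}\|e^{\lambda x_1}u(t)\|\le Ne^{N\lambda^2}\qquad\text{for all }\lambda>0 .
\]
\end{lemma}

\begin{proof}
Rescale so that $T=1$, and put $M=\|V\|_\infty$. By \eqref{E:decay}, the bound holds at $t=0$ and $t=1$. Continuity will follow from the bound, because $\|e^{\lambda x_1}g\|^2\le\|g\|\,\|e^{2\lambda x_1}g\|$.

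In case (b) we use an estimate of Kenig, Ponce and Vega (\cite{KPV}; see \cite[Lemma 1]{EKPV12}). There are $\e_0,c>0$ such that, if $u\in C([0,1],L^2)$ solves $\partial_tu=i(\triangle+\widetilde V)u+G$ and $\|\widetilde V\|_{L^1_tL^\infty_x}\le\e_0$, then
\[
\sup_{[0,1]}\|e^{\lambda x_1}u(t)\|\le c\Big(\|e^{\lambda x_1}u(0)\|+\|e^{\lambda x_1}u(1)\|+\int_0^1\|e^{\lambda x_1}G(t)\|\,dt\Big).
\]
Apply it with $\widetilde V=V\mathbf 1_{x_1>R}$ and $G=iV\mathbf 1_{x_1\le R}\,u$, for a fixed large $R$.

In case (c) we use \cite[Theorem 3]{EKPV10}. It implies that $\sup_{[0,T]}\|e^{\delta|x|^2}u(t)\|<\infty$ for some $\delta>0$, whenever \eqref{E:H} holds, $T/\alpha\beta\le1/4$, and the two functions in $(A')$ are in $L^2$. We apply it with $\alpha$ and $\beta$ multiplied by a large constant, and find that (a) holds.

Assume now (a), with $u\not\equiv0$. Fix $\lambda>0$ and let $J=K-1=2+2M^2$. Take a smooth nondecreasing $\chi$ which is $0$ on $(-\infty,0]$, positive on $(0,\infty)$ and $1$ on $[1,\infty)$. Define
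\[
\psi(s)=\Big(\frac1\lambda+\frac1J\int_0^s\chi(y/L)\,dy\Big)^{-1},\qquad\text{so that}\qquad\psi'=-\frac{\chi(s/L)}J\,\psi^2 .
\]
As $L\to\infty$, $\psi'\to0$ uniformly; to see this, treat $s\le\delta L$ and $s\ge\delta L$ separately. By differentiation, the same is true of $\psi''$ and $\psi'''$. We can therefore fix $L$ so that, for all $R>0$, the function $\varphi(x_1)=\int_0^{x_1}\psi(s-R)\,ds$ satisfies
\[
\varphi''\ge-(\varphi')^2/J,\qquad|\varphi''|\le1,\qquad|4(\varphi')^2\varphi''-\varphi''''|\le1 .
\]
Note that $\varphi$ increases to $\lambda x_1$ as $R\to\infty$. Also $e^\varphi=O(x_1^{K-1})$ as $x_1\to+\infty$, so (a) gives $e^\varphi u\in C([0,1],L^2)$.

By \eqref{E:moll}, $\partial_tf=\cS f+\cA f+F$, where $\cS=-i(2\varphi'\partial_1+\varphi'')$ is symmetric and $\cA=i(\triangle+(\varphi')^2)$ is skew-symmetric. Since $J\ge2$,
\begin{align*}
([\cS,\cA]f,f)&=\int4\varphi''|\partial_1f|^2+\big(4(\varphi')^2\varphi''-\varphi''''\big)|f|^2\,dx\\
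&\ge-\tfrac1J\|2\varphi'\partial_1f\|^2-\|f\|^2\ \ge\ -\tfrac2J\|\cS f\|^2-2\|f\|^2 .
\end{align*}
Let $m=(\cS f,f)/\|f\|^2$ and $\sigma=\|(\cS-m)f\|/\|f\|$. Then $|\partial_t\log\|f\|-m|\le2M$ and
\begin{align*}
m'&=2\sigma^2+\frac{([\cS,\cA]f,f)+2\re((\cS-m)f,F)}{\|f\|^2}\\
&\ge2\sigma^2-\tfrac2J(\sigma^2+m^2)-2-4M\sigma\ \ge\ -\tfrac2J\,m^2-2J .
\end{align*}
Thus $z(t)=\exp\big(\frac2J\int_0^tm\big)$ satisfies $z''\ge-4z$. It follows that $z(t)-2t(1-t)\max z$ is convex, and so $\max z\le2\max\{z(0),z(1)\}$. Consequently
\[
\|f(t)\|\le2^{J/2}e^{4M}\max\{\|f(0)\|,\|f(1)\|\}.
\]
Let $\e\to0$ and then $R\to\infty$.
\end{proof}

The second lemma is the weak form of \eqref{E:MA}. From now on $r=e^\tau$ and $\partial=\partial_\tau$, and double integrals are taken over the strip $\R\times[-\frac\pi4,\frac\pi4]$ with respect to $d\tau\,d\theta$. Put
\[
\cL(a,d,p)=(1-\partial)(2-\partial)a+(2-\partial)d+d_{\theta\theta}+2(1-\partial)p_\theta .
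\]

\begin{lemma}\label{L:2}
Let $u\not\equiv0$ be a solution on $[-1,1]$ with $e^{\lambda x_1}u\in C([-1,1],L^2)$ for all $\lambda>0$. Let $M=4\|V\|_\infty$, and define $W(\tau,\theta)$ by $h=r^2(\frac12+W)$, with $h$ as in \eqref{E:h}. Suppose that $a,d,p$ are smooth real functions on the strip, with compact support in $\{r\ge1+2M\}$, and that
\begin{equation}\label{E:adp}
d/2\le a\le2d,\qquad|p|\le d/4,\qquad d(\tau,\pm\tfrac\pi4)=0 .
\end{equation}
Then, with $N$ depending only on $M$,
\begin{multline}\label{E:weak}
\iint W\cL(a,d,p)-\int\big[d_\theta W\big]_{\theta=-\pi/4}^{\theta=\pi/4}\,d\tau\\
\ge-\iint\Big(a+d-2\sqrt{ad-p^2}\Big)-N\iint e^{-\tau}\big(d+|d_\theta|+|p_\tau|\big).
\end{multline}
\end{lemma}

\begin{proof}
No derivative of $W$ appears in \eqref{E:weak}, so it is enough to prove it with $u_\e$ in place of $u$, for small $\e$. Introduce the symmetric operators
\[
Q=\frac{x_1\cos\theta}{\sqrt2},\qquad P=-\frac{i\sqrt2}{\cos\theta}\,\partial_1-\frac{x_1\sin\theta}{\sqrt2},
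\]
the skew-symmetric operator $\cA=i(\triangle/\cos^2\theta+r^2/2)$, and the function $f=e^{rQ}u_\e(\tan\theta)$. By \eqref{E:moll}, on the support of $d$,
\[
\partial_rf=Qf,\qquad\partial_\theta f=rPf+\cA f+F,\qquad\|F\|\le M\|f\|,
\]
with a new function $F$. Direct calculation gives $[Q,P]=i$ and $P_\theta+[P,\cA]=-Q$.

Let $q=(Qf,f)/\|f\|^2$ and $m=(Pf,f)/\|f\|^2$, and put
\[
A=\frac{2\|(Q-q)f\|^2}{\|f\|^2},\quad B=\frac{2\re((P-m)f,(Q-q)f)}{\|f\|^2},\quad C=\frac{2\|(P-m)f\|^2}{\|f\|^2}.
\]
Because $[Q,P]=i$, we have $2|\im((P-m)f,(Q-q)f)|=\|f\|^2$. The Cauchy--Schwarz inequality then yields the Robertson--Schr\"odinger inequality
\begin{equation}\label{E:RS}
AC-B^2\ge1 .
\end{equation}
The functions $h=\log\|f\|$ and $m$ are smooth in $r$ and Lipschitz in $\theta$. Differentiating them, we get
\[
h_r=q,\quad h_{rr}=A,\quad m_r=B,\quad h_\theta=rm+b_1,\quad m_\theta=rC-h_r+b_2,
\]
where $b_1=\re(F,f)/\|f\|^2$ and $b_2=2\re((P-m)f,F)/\|f\|^2$. In particular, $|b_1|\le M$ and $|b_2|\le M\sqrt{2C}\le M(C+1)$.

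In terms of $W$, $Z=m/r$ and $\widetilde C=C+b_2/r$, these identities read
\begin{equation}\label{E:ident}
\begin{aligned}
A-1&=(1+\partial)(2+\partial)W,&\qquad B&=(1+\partial)Z,\\
\widetilde C-1&=Z_\theta+(2+\partial)W,&\qquad Z&=W_\theta-b_1/r^2 .
\end{aligned}
\end{equation}
Let $\eta=M/r\le\frac12$, so that $\widetilde C\ge(1-\eta)C-\eta$. Nonnegative symmetric $2\times2$ matrices satisfy $\operatorname{tr}(XY)\ge2\sqrt{\det X\det Y}$. Together with \eqref{E:RS} and \eqref{E:adp}, this gives
\[
aA+d\widetilde C-2pB\ge2\sqrt{(1-\eta)ad-p^2}-\eta d\ge2\sqrt{ad-p^2}-N\eta d .
\]
Subtract $a+d$ from both sides and integrate over the strip. By \eqref{E:ident}, and since $d=0$ on the boundary, the left-hand side becomes
\[
\iint W\big[(1-\partial)(2-\partial)a+(2-\partial)d\big]-\iint Z\big[d_\theta+2(1-\partial)p\big].
\]
Substitute $Z=W_\theta-b_1/r^2$ and integrate by parts in $\theta$, using that $p=0$ on the boundary. We obtain the left-hand side of \eqref{E:weak}, plus a term containing $b_1$ which is absorbed in the last integral of \eqref{E:weak}.
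\end{proof}

\begin{remark}
When $V\equiv0$ we have $b_1=b_2=0$, and $A,B,C$ are the entries of the Hessian of $h$ in the polar frame. In that case \eqref{E:RS} is exactly \eqref{E:MA}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T:1}]
Suppose that $u\not\equiv0$. Apply Lemma \ref{L:1}, and then pass to $[-1,1]$ by \eqref{E:appell}. The conclusion of Lemma \ref{L:1} is preserved, so $h\le Nr^2$ for $r\ge1$. The set $\{u(t)\}$ is compact in $L^2$ and does not contain $0$. Hence $\|u(t)\|_{L^2(x_1>-R)}$ is bounded below for some $R$, and $h\ge-Nr$ for $r\ge1$. Therefore
\begin{equation}\label{E:Wbdd}
|W|\le N\quad\text{for }\tau\ge0 .
\end{equation}

At $\theta=\pm\frac\pi4$ we have $Q=x_1/2$, and the exponents \eqref{E:newweights} take the form
\[
\Omega_j(Q)=\tfrac12Q^2\big(1+\gamma_j\log^{-2}Q+O(\log^{-3}Q)\big).
\]
On the corresponding side of the quadrant, $h\le N+\sup_{Q>0}(rQ-\Omega_j(Q))$. For large $r$, the values $Q\notin[r/4,4r]$ contribute at most $r^2/4+N$. For the other values, $\log Q=\tau+O(1)$. Thus, for large $\tau$,
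\begin{equation}\label{E:Wbdry}
W(\tau,-\tfrac\pi4)\le-\frac{\gamma_0}{2\tau^2}+\frac N{\tau^3},\qquad W(\tau,\tfrac\pi4)\le-\frac{\gamma_1}{2\tau^2}+\frac N{\tau^3}.
\end{equation}

We now choose the test functions. For $\Lambda\ge\tau_0$ and $\tau\ge\tau_0$, with $\tau_0$ large, let
\[
Y(\tau)=\tau e^{-\tau/\Lambda},\qquad\sigma(\tau)=\tau^{-1}+\Lambda^{-1}.
\]
Then $|Y^{(j)}|\le\sigma^jY$ for all $j$. The constants below do not depend on $\Lambda$. The function
\[
\kappa(\theta)=\tfrac\theta2\sin2\theta-\tfrac\pi8\sin^22\theta
\]
vanishes at $\pm\frac\pi4$, so $|\kappa|\le N\cos2\theta$, and it satisfies
\begin{equation}\label{E:kappa}
\kappa''+4\kappa=2\cos2\theta-\tfrac\pi4-\tfrac{3\pi}4\cos4\theta .
\end{equation}
Put $k=\frac12Y\cos2\theta+Y'\kappa$ and $g=-\frac\pi8Y'\sin4\theta$, and define
\[
d=(1-\partial)(2-\partial)k,\qquad p=-\tfrac12(2-\partial)g,\qquad a=g_\theta-k_{\theta\theta}-(2-\partial)k .
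\]
Substitution shows that $\cL(a,d,p)=0$. By \eqref{E:kappa},
\[
a-d=g_\theta-(k_{\theta\theta}+4k)+4k_\tau-k_{\tau\tau}=\tfrac\pi2Y'\cos^22\theta+4Y''\kappa-k_{\tau\tau}.
\]
Consequently
\begin{align*}
d&=Y\big(1+O(\sigma)\big)\cos2\theta,\qquad d_\theta(\tau,\pm\tfrac\pi4)=\mp2Y\big(1+O(\sigma)\big),\\
a-d&=\big(\tfrac\pi2Y'\cos2\theta+O(\sigma^2Y)\big)\cos2\theta,\\
2p&=\big(\tfrac\pi2Y'\sin2\theta+O(\sigma^2Y)\big)\cos2\theta .
\end{align*}
Fix $\tau_0$ so large that \eqref{E:adp} and \eqref{E:Wbdry} hold for $\tau\ge\tau_0$, and that $e^{\tau_0}\ge1+2M$. Then
\begin{equation}\label{E:cost}
a+d-2\sqrt{ad-p^2}=\frac{(a-d)^2+4p^2}{a+d+2\sqrt{ad-p^2}}=\frac{\pi^2}{16}\,\frac{(Y')^2}Y\cos2\theta+O(\sigma^3Y).
\end{equation}

Apply Lemma \ref{L:2} to $(\chi a,\chi d,\chi p)$. Here $0\le\chi(\tau)\le1$ is supported in $[\tau_0,L+1]$, equals $1$ on $[\tau_0+1,L]$, and has derivatives bounded independently of $L$. The function $\cL(\chi a,\chi d,\chi p)$ is $O(Y)$, and it vanishes unless $\tau\in[\tau_0,\tau_0+1]\cup[L,L+1]$. By \eqref{E:Wbdd}, the first integral in \eqref{E:weak} is $O(1+Y(L))$.

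Use \eqref{E:Wbdry} in the boundary term and \eqref{E:cost} on the right-hand side, and let $L\to\infty$. Since $\cos2\theta$ has integral $1$ over $[-\frac\pi4,\frac\pi4]$, we find that
\[
(\gamma_0+\gamma_1)\int_{\tau_0}^\infty\frac Y{\tau^2}\,d\tau\le\frac{\pi^2}{16}\int_{\tau_0}^\infty\frac{(Y')^2}Y\,d\tau+N\int_{\tau_0}^\infty(\sigma^3+e^{-\tau})Y\,d\tau+N .
\]
The last integral is bounded uniformly in $\Lambda$. The first two have integrands $e^{-\tau/\Lambda}\tau^{-1}$ and $e^{-\tau/\Lambda}(\tau^{-1}-2\Lambda^{-1}+\tau\Lambda^{-2})$, so each of them equals $\log\Lambda+O(1)$. Letting $\Lambda\to\infty$ gives $\gamma_0+\gamma_1\le\pi^2/16$, contrary to the hypothesis.
\end{proof}

\section{The hypotheses are sharp, and further remarks}

We produce real potentials by means of Madelung's representation $u=\sqrt\rho\,e^{iS}$, as is also done in \cite{FS}. If $\rho>0$ and $S$ are smooth, then $u$ solves the equation with a real potential if and only if $\rho_t+2\nabla\cdot(\rho\nabla S)=0$. The potential is then
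\begin{equation}\label{E:madV}
V=S_t+|\nabla S|^2-\triangle\sqrt\rho/\sqrt\rho .
\end{equation}
In this section $r$ is the radial variable. For a smooth radial $\rho>0$, the continuity equation is solved by
\begin{equation}\label{E:madS}
2r^{n-1}\rho\,S_r=-\int_0^r\rho_t(z,t)z^{n-1}\,dz .
\end{equation}
This $S$ is smooth at the origin, because $2\rho\nabla S=-x\int_0^1\rho_t(zx,t)z^{n-1}dz$.

\begin{lemma}\label{L:3}
Let $I$ be a compact interval and $0<r_0<r_1$. Let $U$ be smooth and radial on $\{r>r_0\}\times I$, and solve the equation there with a smooth real potential. Assume that $U\ne0$ on $\{r=r_1\}\times I$.

Then there is a smooth radial $u$ on $\Rn\times I$ which solves the equation with a smooth real potential, equals $U$ for $r\ge r_1$, and has no zeros for $r\le r_1$. At a given time, $\int_{r<r_1}|u|^2dx$ can be made equal to any sufficiently large number.
\end{lemma}

\begin{proof}
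For some $r_2\in(r_0,r_1)$, $U$ has no zeros on $\{r_2\le r\le r_1\}\times I$. Write $U=|U|e^{i\Sigma}$ there, with $\Sigma$ smooth and radial. Let $0\le\chi(r)\le1$ be smooth, with $\chi=0$ for $r\le r_2$ and $\chi=1$ near $r_1$. Let $\phi\ge0$ be a nonzero smooth radial function supported in $\{r<r_2\}$. For $r\le r_1$ put
\[
\rho=\chi|U|^2+1-\chi+c(t)\phi .
\]
Choose $c(t)$ so that \eqref{E:madS} holds at $r=r_1$ with $\Sigma_r$ in place of $S_r$. This determines $c$ up to an additive constant, which we take large enough to make $c\ge0$.

Define $S$ by \eqref{E:madS} and $S(r_1,t)=\Sigma(r_1,t)$. Near $r_1$, the continuity equations for $S$ and $\Sigma$ show that $r^{n-1}|U|^2(S_r-\Sigma_r)$ is independent of $r$. It vanishes at $r_1$, so $S=\Sigma$ near $r_1$. Take $u=\sqrt\rho\,e^{iS}$ for $r\le r_1$. The additive constant in $c$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
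We may assume that $\gamma_0+\gamma_1=\pi^2/16$ and, by \eqref{E:appell}, work on $[-1,1]$. Let $\delta=(\gamma_1-\gamma_0)/2$. For $\re w>0$ and $\re\zeta\ge0$, set
\[
E_1(w)=\frac\pi{4w}+w^{-3/2},\qquad E(w)=E_1(w)+\frac{i\delta}{w^2},\qquad\mu(\zeta)=E\big(\log(\zeta+3)\big).
\]
For large $|\zeta|$ we have $\mu=O(\log^{-1}|\zeta|)$ and $|\zeta\mu'|+|\zeta^2\mu''|=O(\log^{-2}|\zeta|)$.

Let $\nu=(n-2)/2$ and $\mathcal B(z)=(2z/\pi)^{1/2}e^zK_\nu(z)$, where $K_\nu$ is the modified Bessel function. In the half-plane $\re z>0$, $\mathcal B$ is holomorphic and tends to $1$ as $|z|\to\infty$. Moreover, $r^{-(n-1)/2}\mathcal B(r\zeta)e^{-r\zeta}$ solves $\triangle w=\zeta^2w$ for $r>0$. With $b=1+it$, define
\begin{equation}\label{E:U}
U(x,t)=r^{-\frac{n-1}2}\int_{\re\zeta=\eta}\mathcal B(r\zeta)\,e^{\Phi(\zeta)}\,d\zeta,\qquad\Phi(\zeta)=-r\zeta+\big(b-\mu(\zeta)\big)\zeta^2 .
\end{equation}
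The integrand has Gaussian decay in vertical strips. Hence $U$ is independent of $\eta>0$, is smooth, and solves $\partial_tU=i\triangle U$ for $r>0$.

Let $r$ be large, $\tau=\log r$ and $\zeta_0=r/2b$. The estimates below are uniform for $|t|\le1$. The equation $\Phi'(\zeta)=0$ can be written as
\[
\zeta=\zeta_0+\frac{2\zeta\mu(\zeta)+\zeta^2\mu'(\zeta)}{2b}.
\]
The right-hand side is a contraction of the disc $|\zeta-\zeta_0|\le|\zeta_0|/4$, so there is a solution $\zeta_*=\zeta_0(1+O(\tau^{-1}))$. On the line $\re\zeta=\re\zeta_*$ we have $\Phi''=2b+O(\tau^{-1})$. Therefore $\Phi(\zeta_*+iy)=\Phi(\zeta_*)-(b+O(\tau^{-1}))y^2$ for all real $y$. Taking $\eta=\re\zeta_*$ and using dominated convergence,
\begin{equation}\label{E:saddle}
U(x,t)=i\sqrt{\pi/b}\;r^{-\frac{n-1}2}e^{\Phi(\zeta_*)}\big(1+o(1)\big),\qquad r\to\infty .
\end{equation}

Let $\mu_0=\mu(\zeta_0)$. Then $\mu(\zeta_*)=\mu_0+O(\tau^{-3})$, and the equation for $\zeta_*$ gives $2(b-\mu_0)\zeta_*=r+O(r\tau^{-2})$. Completing the square,
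\[
-\Phi(\zeta_*)=\frac{r^2}{4(b-\mu_0)}+O\Big(\frac{r^2}{\tau^3}\Big)=\frac{r^2}4\Big(\frac1b+\frac{\mu_0}{b^2}+\frac{\mu_0^2}{b^3}+O(\tau^{-3})\Big).
\]
In particular, for large $r$ and all $|t|\le1$, we have $0<|U|\le e^{-r^2/9}$.

At $t=\pm1$ we have $\re b^{-1}=\frac12$, $b^{-2}=\mp\frac i2$, $\re b^{-3}=-\frac14$ and $\arg\zeta_0=\mp\frac\pi4$. By Taylor's formula,
\[
\im\mu_0=\delta\tau^{-2}\mp\tfrac\pi4E_1'(\tau)+O(\tau^{-3}),\qquad\mu_0^2=E_1(\tau)^2+O(\tau^{-3}).
\]
It follows that
\begin{align*}
-\re\Phi(\zeta_*)&=\frac{r^2}8\Big(1\pm\frac\delta{\tau^2}-\frac\pi4E_1'(\tau)-\frac12E_1(\tau)^2+O(\tau^{-3})\Big)\\
&=\frac{r^2}8\Big(1+\frac{\pi^2/32\pm\delta}{\tau^2}+\frac\pi{8\,\tau^{5/2}}+O(\tau^{-3})\Big).
\end{align*}
Here $\pi^2/32-\delta=\gamma_0$ and $\pi^2/32+\delta=\gamma_1$. The term in $\tau^{-5/2}$ dominates the errors, including those in \eqref{E:newweights}. So $U(\pm1)$ satisfy the required weighted bounds outside a ball. Lemma \ref{L:3}, with $r_1$ large, extends $U$ to a solution in $\Rn\times[-1,1]$ whose potential is real, smooth and zero for $r\ge r_1$.

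For the last assertion, first let $n=1$, so that $\mathcal B\equiv1$. In \eqref{E:U}, replace $r$ by $x\in\R$ and take $\eta=0$. This defines a nonzero free wave in $C([-1,1],L^2(\R))$, and \eqref{E:saddle} holds as $x\to+\infty$. When $n>1$, multiply it by a nonzero free wave in the remaining variables.
\end{proof}

The solution in Theorem \ref{T:3} leaves a compact set as an outgoing wave with a polynomial tail. An oscillating potential turns this tail into an incoming wave, which then focuses again. The explicit potential is modelled on that of von Neumann and Wigner \cite{vNW}.

\begin{proof}[Proof of Theorem \ref{T:3}]
By scaling, we may work on $[-1,1]$. We may also assume that $K$ is an integer. Fix $k>1$ with $k^2>2K+1$.

\emph{Step 1: reversing the tail.} For $r>1$ let
\[
\Theta=\frac{r^2}4,\qquad J(r)=\int_r^\infty\frac{\cos(z^2/2)}z\,dz,\qquad R(r)^2=r^{-k^2}e^{(k^2+1)J(r)} .
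\]
Integration by parts gives
\begin{equation}\label{E:J}
J=-r^{-2}\sin(r^2/2)+O(r^{-4}).
\end{equation}
Also $J'=O(r^{-1})$ and $J''=O(1)$. Hence the function
\[
W_0=-R''/R-(1+k^2)\sin\Theta\cos\Theta
\]
is bounded. The definition of $R$ gives $(R^2\Theta')'=-R^2(k^2\cos^2\Theta-\sin^2\Theta)$. Let $X=R\cos\Theta$ and $Y=R\sin\Theta$. Taking real and imaginary parts in
\[
(Re^{i\Theta})''=\Big(\frac{R''}R-\frac{r^2}4+i\,\frac{(R^2\Theta')'}{R^2}\Big)Re^{i\Theta},
\]
we obtain
\[
X''+(\tfrac{r^2}4+W_0)X=-Y,\qquad Y''+(\tfrac{r^2}4+W_0)Y=-k^2X .
\]
Therefore
\[
v(y,s)=r^{-\frac{n-1}2}\big(k\cos(ks)\,X(r)-i\sin(ks)\,Y(r)\big),\qquad r=|y|>1,
\]
solves the equation with the real potential $r^2/4+W_0+(n-1)(n-3)/4r^2$.

Let $s_0=k^{-1}\arctan k$. Then
\begin{equation}\label{E:ends}
v(y,\mp s_0)=\sin(ks_0)\,r^{-\frac{n-1}2}R(r)\,e^{\pm ir^2/4}.
\end{equation}
At $r_1=\sqrt{8\pi}$ we have $Y=0$ and $X>0$, so $v\ne0$ there for $|s|\le s_0$. Use Lemma \ref{L:3} to redefine $v$ for $r<r_1$. We get a smooth radial solution on $\Rn\times[-s_0,s_0]$, with potential $|y|^2/4$ plus a bounded real function. The functions $v(\pm s_0)$ have no zeros, and $(1+|y|)^Kv\in C([-s_0,s_0],L^2)$. The norm $\|v(-s_0)\|$ can be any large number, and it will be fixed in Step 2.

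Apply \eqref{E:lens} with $\ell=\sqrt{1-t^2}$ and $s=\operatorname{artanh}t$. Since $\ell^3\ell''=-1$, this removes the term $|y|^2/4$. We obtain a solution $u$ on $[t_1,-t_1]$, where $t_1=-\tanh s_0$, with a bounded real potential. In particular $\|u(t)\|$ is constant. By \eqref{E:ends}, for large $|x|$ the function $u(x,t_1)$ is $e^{i|x|^2/4(1+t_1)}$ times a positive function, and $\overline{u(x,-t_1)}=u(x,t_1)$.

It remains to continue $u$ to $[-1,t_1]$, with a bounded real potential, so that $u(-1)$ has compact support. The same construction applied to $\overline{u(x,-t)}$ then takes care of $[-t_1,1]$.

\emph{Step 2: a band-limited profile.} For $-1<t\le t_1$ we use \eqref{E:lens} with $\ell=1+t$ and $s=-1/(1+t)$. Let $s_1$ correspond to $t_1$. Then $u(t_1)$ corresponds to a function $w_1=\sqrt{\rho_1}\,e^{iS_1}$, where $\rho_1>0$ and $S_1$ are smooth and radial, and $S_1$ has compact support. For large $r$,
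\[
\rho_1=c_1^2\,r^{-2a}e^{(k^2+1)J(c_2r)},\qquad2a=k^2+n-1 .
\]
The constants $c_1,c_2>0$ do not depend on how $v$ was redefined for $r<r_1$.

Take a smooth radial function $m>0$, with large $L^2$ norm, which equals $c_1r^{-a}$ for large $r$. Since $m$ is a symbol, $\hat m$ coincides with a Schwartz function outside the unit ball. Let $\chi\in C_0^\infty(\Rn)$ be real, radial and equal to $1$ near $0$, and define $w_0$ by $\hat w_0(\xi)=\chi(\xi/L)\hat m(\xi)$. Then $w_0-m\to0$ in the Schwartz topology as $L\to\infty$. Fix $L$ so large that $w_0\ge m/2$. Now fix the free norm in Step 1 so that $\|w_1\|=\|w_0\|$, and put $\rho_0=w_0^2$.

The densities $\rho_0$ and $\rho_1$ are comparable to $(1+r)^{-2a}$, and $|\nabla\rho_j|+|\nabla^2\rho_j|\le N\rho_j$. By \eqref{E:J} and one more integration by parts,
\begin{equation}\label{E:flux}
r^{1-n}\int_r^\infty(\rho_1-\rho_0)z^{n-1}\,dz=O(r^{-2a-3}).
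\end{equation}

\emph{Step 3: joining $w_0$ to $w_1$.} For $s_1-1\le s\le s_1$ put
\[
\rho=\rho_0+\chi_1(s)(\rho_1-\rho_0)-2\chi_2(s)\,\nabla\cdot(\rho_1\nabla S_1).
\]
Here $\chi_1$ and $\chi_2$ are smooth and vanish near $s_1-1$. We require that $0\le\chi_1\le1$, that $\chi_1=1$ near $s_1$, that $\chi_2(s_1)=0$ and $\chi_2'(s_1)=1$, and that $\|\chi_2\|_\infty$ is so small that $\rho>0$.

Define $S$ by \eqref{E:madS}, with $s$ as the time variable. Since $\int\rho_s\,dy=0$, the right-hand side of \eqref{E:madS} equals $\int_r^\infty\rho_sz^{n-1}dz$. By \eqref{E:flux}, both $S_r$ and $\partial_sS_r$ are $O(r^{-3})$. Normalize $S$ to vanish at infinity. Then $S_s$ and $\nabla S$ are bounded, and so is the real potential \eqref{E:madV}.

At $s=s_1-1$ we have $\rho=\rho_0$ and $S=0$. At $s=s_1$ we have $\rho=\rho_1$ and $S=S_1$. So $\sqrt\rho\,e^{iS}$ joins $w_0$ to $w_1$. Undoing \eqref{E:lens}, we have continued $u$, with a bounded real potential, back to a time $t_0\in(-1,t_1)$ at which
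\[
u(x,t_0)=(1+t_0)^{-\frac n2}e^{i|x|^2/4(1+t_0)}\,w_0\big(x/(1+t_0)\big).
\]

\emph{Step 4: focusing.} On $[-1,t_0]$ take $V\equiv0$. By \eqref{E:free}, used backwards in time,
\[
u(x,-1)=c\,e^{-i|x|^2/4(1+t_0)}\,\hat w_0(-x/2),\qquad c\ne0,
\]
and this function has compact support. It belongs to $H^K$, because $(1+r)^Kw_0\in L^2$. Hence $\|(1+|x|)^Ku(t)\|$ is bounded on $[-1,t_0]$. The same bound holds on $[t_0,-t_1]$ by construction.

The pieces join continuously in $L^2$, so they form a solution on $[-1,1]$ with a bounded real potential.
\end{proof}

We close with time-independent potentials, for which the end-point question is raised in \cite{EKPV12}. If the potential depends on a single coordinate, no logarithmic correction is needed. The case $V\equiv0$ of the next result is $(A)$. Its proof is the classical complex-variable one, with eigenfunctions in place of exponentials.

\begin{theorem}\label{T:4}
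Let $V=V(x_1)$ be real and bounded, and let $T/\alpha\beta=1/4$. If $u$ solves \eqref{E:eq} and $e^{x_1^2/\beta^2}u(0),\,e^{x_1^2/\alpha^2}u(T)\in L^2(\Rn)$, then $u\equiv0$.
\end{theorem}

\begin{proof}
Pairing $u$ with free waves in the variables $x_2,\dots,x_n$ reduces the proof to $n=1$. After a dilation and a time translation, the time interval is $[t_0,t_1]=[-\beta/\alpha,\alpha/\beta]$, and the weight at time $t_j$ is $e^{x^2/4(1+t_j^2)}$. By \cite[Theorem 3]{EKPV10}, $u(t)$ has Gaussian decay in $L^2$, uniformly in $t$.

Let $\psi(x,k)$ solve $\psi''+V\psi=-k^2\psi$, with Cauchy data $(1,0)$ or $(0,1)$ at $x=0$. It is entire in $k=\xi+i\eta$. By Gronwall's inequality, $|\psi|\le e^{\lambda|x|}$ for $|k|\ge1$, where $\lambda=|\eta|+\|V\|_\infty/|k|$. The entire function $F(k,t)=\int u(x,t)\psi(x,k)\,dx$ satisfies $F(k,t)=e^{-ik^2t}F(k,0)$. Also, for $|k|\ge1$,
\[
|F(k,t_j)|\le e^{(1+t_j^2)\lambda^2}\int\big|e^{\frac{x^2}{4(1+t_j^2)}}u(x,t_j)\big|\,e^{-\frac{(|x|-2(1+t_j^2)\lambda)^2}{4(1+t_j^2)}}\,dx .
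\]
The integral is bounded, and it tends to $0$ as $\lambda\to\infty$. Since $\lambda^2\le\eta^2+N$, the function $G(k)=e^{k^2}F(k,0)$ satisfies
\[
|G(k)|\le Ne^{(\xi-t_j\eta)^2},\qquad j=0,1,
\]
and $G$ tends to $0$ along the two lines $\xi=t_j\eta$.

These lines are perpendicular, because $t_0t_1=-1$. After a rotation of the variable, $G$ is bounded on $\R$ and $|G(z)|\le Ne^{c(\re z)^2}$ for some $c>0$. We now apply Hardy's lemma (\cite{Har}; see \cite[p.~131]{StSh}) to $e^{-cz^2}G(z)$: an entire function which is $O(e^{c(\im z)^2})$ in $\C$ and $O(e^{-cx^2})$ on $\R$ is a multiple of $e^{-cz^2}$. So $G$ is constant, and hence zero.

Thus $F(\cdot,0)\equiv0$ for both choices of $\psi$. These two functions form the Weyl--Titchmarsh transform of $u(0)$, and that transform is injective on $L^2(\R)$. Hence $u\equiv0$.
\end{proof}

We do not know whether $(A')$ holds at the end-point for every bounded real potential $V=V(x)$ when $n\ge2$. For those potentials, Theorem \ref{T:1} gives uniqueness under the additional logarithmic decay.

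\end{document}
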